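# Perturbative quantum gravity is background independent to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, within locally covariant perturbation theory, that Einstein gravity in any dimension $n\ge3$ can be renormalized so that it is BRST invariant and background independent to all orders. The quantum observables over a family of vacuum backgrounds carry a flat connection, and relational observables have quantizations that are flat sections. This answers a question left open by Tehrani and Zahn. The proof uses no bound from power counting. We also answer Takens' problem for metric field equations in the negative.

## 1. Introduction

Perturbative quantum gravity writes $g=\bar g+h$ and quantizes $h$ on the background $\bar g$. The question is whether the result depends on this split.

**Previous results.**

- Hollands and Wald [HW3] formulated background independence as *perturbative agreement*. They reduced it to the vanishing of a local two-form $E$ on the space of metrics.
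- Zahn [Z1] proved the analogue for background gauge connections when $n\le4$. He also pointed out a gap in the proof that $E=0$, which power counting closes for $n\le4$ [Z1, Rem. 3.9].
- Following a proposal of Hollands, Tehrani and Zahn [TZ] call a gauge theory *background independent* if its bundle of algebras over the classical solutions has a connection that descends to BRST cohomology and is flat there. They proved this for four-dimensional Yang–Mills theory, using renormalizability. Zahn [Z2] then derived an Adler–Bardeen theorem for renormalizable gauge theories.
- For gravity, Brunetti, Fredenhagen and Rejzner [BFR] argued for background independence in another sense, the triviality of the relative Cauchy evolution. Tehrani and Zahn later found infinitely many potential obstructions to the flat connection, and wrote: "We leave open the question whether these obstructions actually occur."

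**New results.**

1. All these obstructions can be removed by local covariant counterterms, for every $n\ge3$ and every cosmological constant (Theorem 1(a),(b)).
2. Relational observables have BRST invariant, background independent quantizations (Theorem 1(c)).
3. The remaining freedom at each order is an invariant Lagrangian of the full metric, up to trivial terms (Theorem 7).
4. The Hollands–Wald form $E$ can be removed in every dimension (Section 4).
5. There are natural divergence-free symmetric tensors that are not variational (Theorem 8).

**Method.** The gauge anomaly, the incompatibility of the connection with BRST, and the curvature of the connection are components of one cocycle of an extended BRST differential. Once $E$ is removed, this cocycle is both covariant and consistent. We show that every such cocycle is exact.

The extended differential goes back to [KZ]. It has been used to organize background-field counterterms in [An, B+]. The ordinary local BRST cohomology of gravity was computed in [BBH].

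**Scope.** All statements concern formal power series in pure gravity. I make no claim about matter couplings, states or convergence. The analytic foundations are those used for gravity in [BFR, TZ]. They are stated as (F1)–(F4) below and are not reproved. Neither perturbative agreement nor the absence of any anomaly is assumed.

## 2. Setting and main theorem

### 2.1 Conventions

All brackets and symmetries are graded. Formulas written for even arguments extend to odd ones by multiplying with Grassmann constants. Conjugation is defined so that expressions with real coefficients are real.

A *natural* tensor is a metric contraction of a polynomial in the cosmological constant $\Lambda$, the curvature, other tensor fields, and their covariant derivatives. No orientation is used. Equivalently, it is a polynomial in $\Lambda$ and the Taylor coefficients of the fields in normal coordinates, equivariant under $O=O(n-1,1)$. A *natural functional* is the formal integral of a natural density, modulo densities whose Euler derivatives all vanish.

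In normal coordinates a metric is $\eta+\nu(y)$, where $\nu$ lies in the space $\mathcal N$ of formal symmetric tensors with $\nu_{ab}y^b=0$. We use the standard splitting

$$\{\text{formal symmetric tensors}\}=\mathcal N\oplus\{\mathcal L_\xi\eta:\ \xi(0)=0\},\tag{1}$$

in which $\xi$ is unique modulo $\mathfrak o(n-1,1)$.

### 2.2 The classical theory

Take a metric $g$, an auxiliary covector $b$, and a ghost vector field $c$ of ghost number 1. Their antifields $g^*,b^*,c^*$ are densities of ghost numbers $-1,-1,-2$. Put

$$S_{BV}=\int\big(R-2\Lambda-\tfrac12 b^\mu b_\mu\big)\mathrm{vol}_g-\int\big(\mathcal L_cg\cdot g^*+\mathcal L_cb\cdot b^*+c^\nu\partial_\nu c^\mu\,c^*_\mu\big).$$

Then $(S_{BV},S_{BV})=0$. The antibracket is normalized so that $s=(S_{BV},\cdot)$ satisfies $sg=\mathcal L_cg$.

Write $g=\bar g+h$, where $\bar g$ need not solve Einstein's equations. Let $\delta$ be the exterior derivative on the space of backgrounds, at fixed values of the other fields. Treat $\gamma=\delta\bar g$ as an odd field of ghost number 1. The functional

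$$\Sigma'=S_{BV}+\int\gamma\cdot g^*$$

satisfies $\delta\Sigma'+\frac12(\Sigma',\Sigma')=0$, because $S_{BV}$ depends on $\bar g$ and $h$ only through their sum.

To fix the gauge, let

$$\Psi=\int b^{*\mu}\big(\bar\nabla^\nu h_{\mu\nu}-\tfrac12\bar\nabla_\mu h^\nu{}_\nu\big),\qquad \Sigma=e^{(\Psi,\cdot)}\Sigma'-\delta\Psi .$$

Since $(\Psi,\delta\Psi)=0$, this is a gauge transformation in a differential graded Lie algebra. Hence

$$\delta\Sigma+\tfrac12(\Sigma,\Sigma)=0,\tag{2}$$

and the differential $Q=\delta+(\Sigma,\cdot)$ is conjugate to $Q'=\delta+(\Sigma',\cdot)$.

The $\gamma$-free part of $Q$ is the gauge-fixed BRST differential. Its part linear in $\gamma$ is

$$\hat{\mathcal D}=\mathcal D-(\mathcal D\Psi,\cdot),\qquad \mathcal D=\delta-\int\gamma\cdot\frac{\delta}{\delta h},$$

the classical connection of [TZ].

The propagating fields are $\varphi=(h,c,b^*)$, with $b^*$ as the antighost. The remaining variables $\varphi^\ddagger=(g^*,c^*,b)$ are *sources*. Write $\Phi=(\varphi,\varphi^\ddagger)$.

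Let $S_0=\frac12\langle\varphi,P\varphi\rangle$ be the part of $\Sigma$ that is quadratic in $\varphi$ and free of sources and $\gamma$. It is the graviton and ghost action in Feynman–de Donder gauge, with no Nakanishi–Lautrup field. For $n\ge3$ and every $\bar g$, the operator $P$ is normally hyperbolic up to an invertible algebraic factor. Its retarded and advanced Green operators are $\Delta^r$ and $\Delta^a$.

Let $\mathfrak L$ be the space of formal series in $\hbar,\Phi,\gamma$ whose terms are natural functionals. We use two gradings:

- $\mathrm{Deg}=\deg_\Phi+2\deg_\hbar$;
- the *weight*, which is 1 for $\varphi$ and 2 for each of $\varphi^\ddagger,\gamma,\hbar$.

### 2.3 The quantum framework

Write $\ell_f=\langle f,\varphi\rangle$, and let $\partial_\psi$ be the functional derivative in the direction $\psi$.

**(F1) Algebras.** Each globally hyperbolic $(M,\bar g)$ has an off-shell $*$-algebra $(\mathcal W,\star)$ of microcausal polynomial functionals of $\Phi$. The product preserves Deg, sources are central, and

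$$[\ell_f,X]=i\hbar\,\partial_{(\Delta^a-\Delta^r)f}X.$$

The maps $\partial_\psi$ and $k=(S_0,\cdot)$ are derivations. The on-shell algebra is the quotient by the functionals that vanish when $P\varphi=0$.

**(F2) Time-ordered products.** There are graded symmetric multilinear maps $T$ from compactly supported local functionals to $\mathcal W$. They are local, covariant and unitary, and satisfy the regularity and scaling axioms of [HW2], with $\Lambda$ treated as a squared mass. They preserve Deg and ghost number, commute with $\partial_\psi$, and treat sources and constants as coefficients. With one argument, $T$ is injective. Put

$$\mathcal S(F)=T(e^{iF/\hbar}),\qquad T_F(Y)=T(Y\otimes e^{iF/\hbar}).$$

If $\operatorname{supp}F_1\cap J^-(\operatorname{supp}F_2)=\emptyset$, then

$$\mathcal S(F_1+G+F_2)=\mathcal S(F_1+G)\star\mathcal S(G)^{-1}\star\mathcal S(G+F_2).\tag{3}$$

Linear fields satisfy

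$$\tfrac i\hbar T(\ell_f\otimes Y)=L_fT(Y),\qquad L_f:=\tfrac i\hbar\,\ell_f\star{}-\partial_{\Delta^rf}.\tag{4}$$

**(F3) Retarded variation.** Let $\bar g_u$, $u\in U\subset\mathbb R^d$, be a smooth family of globally hyperbolic metrics that agree outside a compact set. Then $\delta=d_U$ and $\gamma=d_U\bar g_u$. Using Hadamard two-point functions that agree in the past, the derivative of the retarded Møller map is

$$\delta^rX=\delta X-\partial_{\Delta^r(\delta P)\varphi}X .$$

The operator $D=\delta^r+k$ is a real derivation of $\mathcal W$-valued forms on $U$, and $D^2=0$. The advanced variation is

$$\delta^a=\delta^r+\tfrac i\hbar[J_0,\cdot],\qquad J_0=T(\delta S_0).$$

By local covariance, $\delta^r\mathcal S(F)=\frac i\hbar T_F(\delta F)$ if $\operatorname{supp}\gamma$ misses $J^-(\operatorname{supp}F)$. The same holds for $\delta^a$ with $J^+$.

**(F4) Local terms are natural.** Consider a finite sum of $\star$-products of time-ordered products of natural fields, and of images of these under $k$ or $\delta^r$. Regard it as a multilinear function of the test tensors, and of $\gamma$ if present. If it is a multiple of the unit and is supported on the total diagonal, then it is a natural functional of these arguments.

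For (F1) and (F2) see [HW1, HW2, HW3, H, Fr]. For (F3) see [HW3, Z1, TZ]. Statement (F4) is the polynomiality argument of [HW1], applied to $k$ in [H] and to $\delta^r$ in [HW3, §6.2], with the corrections of [Z1, §3.3 and App. A]. It does not involve the step of [HW3] that has the gap. The published proofs are written for scalar, Dirac or Yang–Mills multiplets. As in [BFR, TZ], we use them for the normally hyperbolic tensor multiplet above.

From now on we adjoin $\hbar^{-1}$ to $\mathcal W$ and complete with respect to the weight.

### 2.4 Main theorem

As in [TZ], let $M$ have compact Cauchy surfaces. A *vacuum family* is a smooth family $\bar g_u$ with a common Cauchy temporal function $t$, such that $\bar g_u$ solves Einstein's equations on $|t|\le3$ and is independent of $u$ on $|t|\ge4$. Any smooth family of globally hyperbolic vacuum solutions gives one, locally in $u$, by interpolating on $3\le|t|\le4$.

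Choose a cutoff $\chi(t)$ that is supported in $|t|<3$ and equals 1 on $|t|\le2$. For an interaction $V=\Sigma-S_0+O(\hbar)\in\mathfrak L$ of ghost number 0, let $V_\chi$ be obtained by multiplying its density by $\chi$. We choose the density so that its classical part without sources and $\gamma$ has no quadratic term, and has linear term $h$ times the Einstein equations of $\bar g$.

On a vacuum family this linear term drops out of $V_\chi$. The $\Phi$-independent part gives a scalar phase, which cancels in all interacting quantities. Every other term has weight at least 3. The interacting time-ordered products

$$\mathcal R(Y)=\mathcal S(V_\chi)^{-1}\star T_{V_\chi}(Y)$$

are therefore well defined. They are forms on $U$. Their zero-form parts $\mathcal R_0(Y)$ are the usual interacting fields for the $\gamma$-free part of $V$.

**Theorem 1.** Let $n\ge3$, and let $T$ be any system of time-ordered products as above. There are real natural counterterms $V_l$, the same for all backgrounds, such that $V=\Sigma-S_0+\sum_{l\ge1}\hbar^lV_l$ has the following properties on every vacuum family.

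**(a)** There is a real odd element $q=q_0+q_1+\dots$, with $q_p$ a $\mathcal W$-valued $p$-form, such that

$$Dq+\tfrac i\hbar\,q\star q=0.$$

Thus $\mathfrak D=D+\frac i\hbar[q,\cdot]$ is a derivation of square zero. Its components by form degree satisfy

$$\mathfrak D_0^2=0,\qquad[\mathfrak D_0,\mathfrak D_1]=0,\qquad\mathfrak D_1^2=-[\mathfrak D_0,\mathfrak D_2].$$

In particular, the connection $\mathfrak D_1=\delta^r+\frac i\hbar[q_1,\cdot]$ descends to the cohomology of the BRST differential $\mathfrak D_0$ and is flat there. This holds off shell and on shell. On shell, $\mathfrak D_0$ is generated by the nilpotent charge $q_0$.

**(b)** For local $F$ supported in $|t|<1$,

$$\mathfrak D\,\mathcal R(e^{iF/\hbar})=\tfrac i\hbar\,\mathcal R\big(N(F)\otimes e^{iF/\hbar}\big),\qquad N(F)=QF+\tfrac12(F,F)+O(\hbar).$$

The map $N$ is local, covariant and independent of $\chi$.

**(c)** Let $X=(X^1,\dots,X^r)$ be natural scalars of the metric, let $f\in C^\infty(\mathbb R^r)$, and let $\mathcal O\subset\{|t|<1\}$ be open. Suppose that $\mathcal O\cap X[\bar g_u]^{-1}(\operatorname{supp}f)$ stays in a fixed compact subset of $\mathcal O$. Then the relational observable

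$$F=\int_{\mathcal O}f(X[\bar g+h])\,\mathrm{vol}_{\bar g+h}$$

has a local completion $\hat F=F+O(\hbar)$ with $\mathfrak D\mathcal R(\hat F)=0$. Hence $\mathcal R_0(\hat F)$ is BRST invariant, and its class is a flat section.

Part (b) identifies $\mathfrak D_1$ as the quantization of $\hat{\mathcal D}$. Indeed, if a zero-form $F$ is annihilated by the $\gamma$-free linear part of $N$, then the one-form part of (b) gives

$$\mathfrak D_1\mathcal R_0(F)=\mathcal R_0\big(\hat{\mathcal D}F+O(\hbar)\big)\quad\text{modulo }\operatorname{im}\mathfrak D_0 .$$

Part (c) covers observables in which curvature scalars serve as coordinates, as in [BFR, Kh].

## 3. One Ward identity for gauge and background variations

The following proposition combines the anomalous master Ward identity [H, FR, Fr] with the defect of perturbative agreement [HW3, Z1]. We need it for off-shell backgrounds, so we give the proof. Put $\mathcal K_0=D+\frac i\hbar J_0\star{}$.

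**Proposition 2.** There are unique graded symmetric multilinear maps $A_m$, $m\ge1$, on local functionals such that, with $A(F)=\sum_mA_m(F,\dots,F)/m!$,

$$\mathcal K_0\mathcal S(F)=\tfrac i\hbar T_F\big(\delta S_0+\delta F+kF+\tfrac12(F,F)+A(F)\big).\tag{5}$$

They have the following properties.

1. $A_m$ is a real natural multidifferential operator of ghost number 1. It is the sum of a part linear in $\gamma$, which preserves the number of sources, and a $\gamma$-free part, which lowers that number by one.
2. $A_m$ commutes with functional differentiation. It vanishes if an argument has degree at most 1 in $\Phi$.
3. $A_m=O(\hbar)$, and $\mathrm{Deg}\,A_m(F_1,\dots,F_m)-2=\sum_i(\mathrm{Deg}\,F_i-2)$.

*Proof.* The identity holds for $F=0$. Suppose the $A_j$ with $j<m$ have been constructed. Let $\mathcal X(F)$ be the left side of (5) minus the right side, computed with these maps only. It begins at order $m$ in $F$, with a multilinear term $X_m$. We must show that $X_m=\frac i\hbar T\circ A_m$ for a local $A_m$. Uniqueness then follows from injectivity of $T$.

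The terms containing $\delta F$ cancel by the Leibniz rule. We may therefore take all arguments independent of $u$.

*Step 1: support.* Let $F_1,F_2$ be as in (3). Differentiating (3) gives

$$T_{F_1+F_2}(G)=T_{F_1}(G)\star\mathcal S(F_2)+\mathcal S(F_1)\star T_{F_2}(G)-\mathcal S(F_1)\star T(G)\star\mathcal S(F_2).$$

Use this with $G=\delta S_0$. The other insertions in (5) are additive for disjoint supports, and $D$ is a derivation. Hence

$$\mathcal X(F_1+F_2)=\mathcal X(F_1)\star\mathcal S(F_2)+\mathcal S(F_1)\star\mathcal X(F_2).$$

The right side has no mixed term of order $m$. Any configuration of points off the total diagonal splits into two causally ordered groups. So $X_m$ is supported on the diagonal of its $m$ arguments.

By (F3) and (3), the part of $\mathcal X$ linear in $\gamma$ vanishes if $\gamma$ misses $J^-(\operatorname{supp}F)$. It also vanishes if $\gamma$ misses $J^+(\operatorname{supp}F)$, because

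$$\delta^r\mathcal S+\tfrac i\hbar J_0\star\mathcal S=\delta^a\mathcal S+\tfrac i\hbar\,\mathcal S\star J_0.$$

Thus $X_m$ is supported on the total diagonal, including the argument $\gamma$.

*Step 2: field derivatives.* For a configuration $\psi$ of $\varphi$, the definitions give

$$[\mathcal K_0,\partial_\psi]=\partial_{\delta\psi}-L_{(\delta P)\psi}-(\ell_{P\psi},\cdot).\tag{6}$$

Let $\delta\psi=0$. By (4),

$$\partial_\psi\mathcal K_0\mathcal S(F)=\mathcal K_0\partial_\psi\mathcal S(F)+\tfrac i\hbar T_F\big(\ell_{(\delta P)\psi}+(\ell_{P\psi},F)\big).$$

The last term is exactly what $\partial_\psi$ produces from the explicit occurrences of $S_0$ on the right of (5). Therefore

$$\partial_\psi\mathcal X(F)=\mathcal X'(F)[\partial_\psi F].$$

For derivatives with respect to sources this is immediate. So $X_m$ commutes with functional differentiation.

*Step 3: linear arguments.* For $f$ independent of $u$,

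$$[\mathcal K_0,\ell_f\star{}]=(\delta^a\ell_f)\star{}=-\ell_{(\delta P)\Delta^rf}\star{}.$$

Apply (6) to $\psi=\Delta^rf$, for which $\delta\psi=-\Delta^r(\delta P)\psi$. Together these give

$$[\mathcal K_0,L_f]=(\ell_f,\cdot).$$

With (4), it follows that $\mathcal X'(F)[\ell_f]=L_f\mathcal X(F)$.

Next let $\ell$ be linear in the sources, so that $(G,\ell)=\partial_\psi G$ for a compactly supported $\psi$. Equation (4) with $f=P\psi$ reads

$$T_F(\partial_\psi S_0+\partial_\psi F)=\partial_\psi S_0\star\mathcal S(F).$$

This gives $\mathcal X'(F)[\ell]=\frac i\hbar\ell\,\mathcal X(F)$. The same formula holds for constant $\ell$.

In every case the right side has order at least $m$ in $F$. Hence $X_m(\ell,F,\dots,F)=0$.

*Step 4: construction.* We look for $A_m$ in the form

$$A_m(F_1,\dots,F_m)[\Phi]=a_m\big(F_1[\Phi+\cdot],\dots,F_m[\Phi+\cdot]\big),$$

with $a_m$ scalar valued, and define $a_m$ by induction on the total degree of its arguments.

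For given monomials $F_i$, let $A_m^<$ be the part of this expression already fixed in lower degree. By Step 2, $\frac\hbar iX_m-T(A_m^<)$ has zero functional derivative, so it is a multiple of the unit. By Step 1 and (F4) it is natural. Define $a_m(F_1,\dots,F_m)$ to be this quantity.

Property 2 follows from Steps 2 and 3. The grading statements follow from (5). In particular, on monomials of degrees $d_i$ the form $a_m$ is proportional to $\hbar^{1+\sum(d_i-2)/2}$. It vanishes unless every $d_i\ge2$, so $A_m=O(\hbar)$.

Finally, let $F$ be real and let $\epsilon$ be a real odd constant. Then $\mathcal S(F)$ is unitary, so $\mathcal S(F)^{-1}\star\epsilon\mathcal K_0\mathcal S(F)$ is anti-Hermitian. The injective map $G\mapsto\mathcal S(F)^{-1}\star T_F(G)$ commutes with conjugation. Hence the insertion in (5) is real. ∎

## 4. Removing the Hollands–Wald obstruction

**Lemma 3.** The functional $E=A_1(\delta S_0)$ is $\hbar$ times a natural functional of $\bar g$ and $\gamma$ alone, quadratic in $\gamma$. It satisfies $\mathcal K_0^2=\frac i\hbar E$ and $\delta E=0$.

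*Proof.* Since $\delta S_0$ is quadratic in $\varphi$, the first statement follows from properties 1–3.

Since $D$ is a derivation with $D^2=0$, the operator $\mathcal K_0^2$ is left multiplication by $\frac i\hbar\mathcal K_0J_0$. The first order of (5) reads

$$\mathcal K_0T(G)=T(\delta G+kG+A_1G)+\tfrac i\hbar T(\delta S_0\otimes G).$$

Put $G=\delta S_0$. Then $\delta G=kG=0$, and $T(G\otimes G)=0$ because $G$ is odd. Thus $\mathcal K_0J_0=E$. Finally, $[\mathcal K_0,\mathcal K_0^2]=0$ gives $\delta E=0$. ∎

Calculations of the following kind go back to Anderson [A]; see [FP] for their use for Euclidean anomalies. We need a polynomial, Lorentzian, unoriented version.

**Proposition 4.** Let $n\ge2$. Every $\delta$-closed natural functional of $(\bar g,\gamma)$ that is quadratic in $\gamma$ is $\delta$ of a natural functional.

*Proof.* Let $\Omega^{p,j}$ be the space of natural spacetime $p$-forms, twisted by the orientation line, of degree $j$ in $\gamma$. With the spacetime differential $d$ and with $\delta$, these form a bicomplex. The parameter $\Lambda$ is a spectator.

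*Rows.* For $j\ge1$, the differential $d$ is exact in degrees $p<n$. To see this, filter by the total number of derivatives on the $j$ factors $\gamma$. On the associated graded space, $d$ is exterior multiplication by $\xi_1+\dots+\xi_j$, acting on polynomials in covectors $\xi_1,\dots,\xi_j$. This Koszul complex is exact below the top degree. Taking the components of the required type under $O$ and under permutations preserves exactness.

*Descent.* Represent the functional by $e^{n,2}\in\Omega^{n,2}$. Integration by parts gives $\delta e^{n,2}+de^{n-1,3}=0$ with $e^{n-1,3}$ natural. Exactness of the rows continues this to a $(d+\delta)$-cocycle

$$\tilde e=e^{n,2}+\dots+e^{0,n+2}.$$

If $\tilde e=(d+\delta)\vartheta$, then $\int e^{n,2}=\delta\int\vartheta^{n,1}$. It therefore suffices to show that the total cohomology vanishes in degree $n+2$.

*The total complex.* The total complex consists of the polynomial, diffeomorphism invariant, twisted forms on the space of infinite jets of metrics. Normal coordinates identify that space with $\mathrm{Fr}\times_O\mathcal N$, where $\mathrm{Fr}$ is the bundle of formal coordinate systems.

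Diffeomorphisms act only on $\mathrm{Fr}$. The invariant forms there are the continuous cochains $C^*(W_n)$ of the Lie algebra of formal vector fields, generated by the Maurer–Cartan form $\varpi$. Thus the total complex is the $O$-basic part of

$$C^*(W_n)\otimes\Omega_{\rm pol}(\mathcal N)\otimes\det .$$

The two notions of polynomiality agree. Indeed,

$$dx=\varpi(0),\qquad\gamma=d\nu-\mathcal L_\varpi(\eta+\nu).$$

On the horizontal spaces, where the $\mathfrak o$-component of $\varpi$ vanishes, the splitting (1) solves these equations for $\varpi$ and $d\nu$ order by order in $y$. The coefficients are polynomial in $\nu$.

Contraction with the Euler vector field of $\mathcal N$ preserves basic forms. It is a homotopy that removes all terms of positive degree in $(\nu,d\nu)$. The total cohomology is therefore $H^*(W_n,O;\det)$. After complexification the signature is irrelevant, and this is the part of $H^*(W_n,SO(n))$ that is odd under reflections.

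By the Gelfand–Fuks theorem [BH; Fu, Ch. 2], the characteristic map identifies $H^i(W_n,SO(n))$ with $H^i(BSO(n);\mathbb R)$ for $i\le2n$. The reflection-odd classes are the Euler class times polynomials in the Pontryagin classes. They occur only for even $n$, in degrees $n,n+4,n+8,\dots$. Since $n+2\le2n$, there is none in degree $n+2$. ∎

Choose a real natural $\theta$, linear in $\gamma$, with $\hbar\,\delta\theta=-E$. Replacing $J_0$ by $J_0+\hbar\theta$ is a finite renormalization of the stress tensor. Nothing specific to gravitons was used, so this removes $E$ for any natural normally hyperbolic tensor multiplet.

Put

$$\mathcal K=\mathcal K_0+i\theta,\qquad B(F)=\delta(S_0+F)+\tfrac12(S_0+F,S_0+F)+\hbar\theta+A(F).$$

Then

$$\mathcal K^2=0,\qquad\mathcal K\mathcal S(F)=\tfrac i\hbar T_F(B(F)).\tag{7}$$

Differentiating in $F$ gives

$$\mathcal KT_F(G)=T_F\big(B'(F)G\big)+\tfrac i\hbar T_F\big(B(F)\otimes G\big).\tag{8}$$

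Take $G=B(F)$. The left side vanishes by (7), and the last term vanishes because $B(F)$ is odd. Since $T_F$ is injective on local functionals, we obtain the consistency condition

$$B'(F)\,B(F)=0.\tag{9}$$

## 5. Covariant consistent anomalies are trivial

For Theorem 1(c) we need a variant $\mathfrak L_f$ of $\mathfrak L$. In it, each term carries one factor $f_\alpha=(\partial^\alpha f)(X[\bar g])$, and identities are required for all $f$. The jet of $f$ at a point is arbitrary, so the $f_\alpha$ can be treated as algebraically independent scalar variables.

**Theorem 5.** Let $n\ge3$. Then $H^1(\mathfrak L,Q)=H^1(\mathfrak L_f,Q)=0$. Every class in $H^0(\mathfrak L,Q)$ is represented, at each order in $\hbar$, by $\int L[\bar g+h]$ with $L$ a natural density of the metric.

Give $g^*$ and $b^*$ antifield number 1, and give $c^*$ antifield number 2. Then $s=\kappa+\lambda$, where $\kappa$ lowers this number by one and $\lambda$ preserves it. The Koszul–Tate differential $\kappa$ annihilates $g,b,c$, and its action on the antifields does not involve $c$. We first prove the covariant form of its acyclicity; compare [BBH].

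**Lemma 6.** Let $e$ be a natural tensor in $g,b,c$ and the antifields, of fixed ghost number and fixed positive antifield number. If $\kappa e=0$, then $e=\kappa e'$ with $e'$ natural. Factors $f_\alpha$ and formal series in $b$ are allowed.

*Proof.* Work in $g$-normal coordinates. The jets of $c$ and the $f_\alpha$ are spectators. Assign dimension 0 to $g$, dimension 1 to a derivative and to $b,b^*$, dimension 2 to $\Lambda,g^*$, and dimension 3 to $c^*$. Then $\kappa$ preserves dimension.

Count polynomial degree in the remaining Taylor coefficients and in $\Lambda$, with $\Lambda$ counted twice. This degree never exceeds the dimension. Write $\kappa=\kappa_0+\kappa'$, where $\kappa'$ raises the degree and, up to nonzero constants,

$$\kappa_0b^*=b,\qquad\kappa_0g^*=G^{\rm lin}(\nu),\qquad\kappa_0c^*=\partial\cdot g^*.$$

Here $G^{\rm lin}$ is the linearized Einstein tensor, with symbol $G(\xi)$.

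On generators, the sequence $c^*\to g^*\to\nu$ is described by

$$0\to\mathbb R^n[\xi]\xrightarrow{\ v\,\mapsto\,\xi_av_b+\xi_bv_a\ }S^2\mathbb R^n[\xi]\xrightarrow{\ G(\xi)\ }S^2\mathbb R^n[\xi].$$

Here we use that, by (1), a gauge invariant linear form vanishes if it vanishes on $\mathcal N$.

This sequence is exact. The first map is injective. If $G(\xi)\tau=0$, then the linearized Ricci tensor of $\tau$ vanishes, since $n\ne2$. Dividing by $\xi^2$ gives $\tau_{ab}=\xi_av_b+\xi_bv_a$ with $v$ rational. The equation $2\xi_av_a=\tau_{aa}$ shows that $v_a$ can have a pole only along $\xi_a=0$. For $b\ne a$, the equation $\xi_bv_a=\tau_{ab}-\xi_av_b$ excludes that pole. So $v$ is polynomial.

By complete reducibility, the generators split $O$-equivariantly into contractible pairs and generators of antifield number zero. This gives an equivariant operator $\sigma$ with $\kappa_0\sigma+\sigma\kappa_0=1$ in positive antifield number. It preserves dimension, degree, and the degree in $(b,b^*)$.

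If $\kappa e=0$, then

$$e-\kappa\sigma e=-(\sigma\kappa'+\kappa'\sigma)e$$

is again a cycle, and its lowest degree is higher. Iteration terminates in each dimension. No step lowers the degree in $(b,b^*)$, so the construction extends to formal series in $b$. ∎

*Proof of Theorem 5.* We may replace $Q$ by $Q'$ and work at a fixed order in $\hbar$. The argument is the same for $\mathfrak L$ and $\mathfrak L_f$.

*Step 1: eliminating the background.* Change variables from $(\bar g,h,\gamma)$ to

$$g=\bar g+h,\qquad h,\qquad z=\mathcal L_cg-\gamma.$$

By Taylor expansion, this is an invertible transformation of formal series of natural functionals.

In the new variables, $Q'h=z$ and $Q'z=0$. On $g,b,c$ and the antifields, $Q'$ acts as $s$, which does not involve $h$ or $z$. Let $\rho$ be the odd derivation that commutes with spacetime derivatives, sends $z$ to $h$, and annihilates the other variables. It preserves naturality, and $Q'\rho+\rho Q'$ counts the degree in $(h,z)$.

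Every cocycle is therefore cohomologous to a natural $s$-cocycle $a$ that depends only on $g,b,c$ and the antifields. Expand $a=a_0+a_1+\dots$ by antifield number.

*Step 2: if $a$ has ghost number $j\ge0$ and $a_0=0$, then $a$ is exact.* This uses an argument of Henneaux [He]. Let $a_p$ be the lowest nonzero component, so that $\kappa a_p=0$. It has degree $p+j>0$ in $c$. Hence

$$a_p=\frac1{p+j}\int c^\mu e_\mu,\qquad e_\mu=\frac{\delta a_p}{\delta c^\mu}.$$

Since $\kappa$ does not involve $c$, we have $\kappa e_\mu=0$ identically. By Lemma 6, $a_p=\kappa y_{p+1}$ for a natural functional $y_{p+1}$. Then $a-sy_{p+1}$ begins at antifield number $p+1$. Repeat. The sum of the $y_{p+1}$ converges formally, because their degrees in $c$ tend to infinity.

*Step 3: ghost number one.* Integrate by parts to write $a_0=\int c^\mu\alpha_\mu$, where $\alpha$ is a natural covector density in $g$ and $b$. Naturality gives $\lambda\alpha=\mathcal L_c\alpha$. The Lie derivative of the density $c^\mu\alpha_\mu$ is a divergence, and $\mathcal L_cc=2c^\nu\partial_\nu c$. So

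$$\int c^\mu(\mathcal L_c\alpha)_\mu=2\int c^\nu\partial_\nu c^\mu\,\alpha_\mu .$$

Consequently

$$\lambda a_0=\int c^\nu\partial_\nu c^\mu\,\alpha_\mu-\int c^\mu(\mathcal L_c\alpha)_\mu=-\int c^\nu\partial_\nu c^\mu\,\alpha_\mu .$$

This mismatch between the coefficients 1 and 2 is also the mechanism of [HW3, Thm. 5.1] and [Z1, Prop. 3.2].

The cocycle condition contains the equation $\lambda a_0+\kappa a_1=0$. Its Euler derivative in $c$ is

$$c^\nu\partial_\nu\alpha_\mu+(\partial_\mu c^\nu)\alpha_\nu+(\partial_\nu c^\nu)\alpha_\mu=\kappa\beta_\mu ,$$

with $\beta$ natural and linear in the jets of $c$. In normal coordinates, take the coefficient of $\partial_\nu c^\rho$ and contract $\nu$ with $\rho$. This operation is $O$-equivariant and commutes with $\kappa$ up to sign. It gives

$$(n+1)\,\alpha_\mu=\kappa\beta'_\mu$$

with $\beta'$ natural. Hence $a_0$ is $\kappa$-exact and can be removed by subtracting a coboundary. Step 2 now shows that $a$ is exact.

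*Step 4: ghost number zero.* Write $a_0=\int L[g]+\int b_\mu Y^\mu$ with $L$ and $Y$ natural. The first term is $s$-closed. The second is $\kappa$-exact, because $\kappa b^*$ is $b$ up to an invertible factor. After subtracting the first term and a coboundary, Step 2 applies. ∎

## 6. The counterterms

Let $V=\Sigma-S_0+O(\hbar)\in\mathfrak L$ have ghost number zero. We first check that $B(V)\in\mathfrak L$ is defined, even for off-shell backgrounds.

Terms of degree at most 1 in $\Phi$ do not contribute to $A$. All other terms of $V$ have weight at least 3. By Proposition 2, $A_m(V,\dots,V)$ then has weight at least $m+1$. So $A(V)$ converges formally, and so does its derivative.

Identity (9) also holds for $V$. To see this, multiply its density by a cutoff, and take $\Phi$ and the variations $\gamma_a$ supported where the cutoff is 1. Then apply (9) to the family $\bar g+\sum_au^a\gamma_a$ at $u=0$.

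**Theorem 7.** There is a real $V=\Sigma-S_0+\sum_{l\ge1}\hbar^lV_l\in\mathfrak L$ with

$$B(V)=0.\tag{10}$$

Every solution modulo $\hbar^l$ extends to all orders. The admissible choices of $V_l$ differ precisely by terms $\int L[\bar g+h]+QY$. Every $Q$-closed $F\in\mathfrak L_f$ of ghost number zero has a completion $\hat F=F+O(\hbar)\in\mathfrak L_f$ with $B'(V)\hat F=0$.

*Proof.* By (2) and Proposition 2,

$$B(V)=O(\hbar),\qquad B'(V)=Q+O(\hbar).$$

Suppose $B(V)=\hbar^la+O(\hbar^{l+1})$. Then (9) gives $Qa=0$. By Theorem 5, $a=-QV_l$ for some $V_l$, which can be taken real because $a$ is real. Hence

$$B(V+\hbar^lV_l)=\hbar^l(a+QV_l)+O(\hbar^{l+1})=O(\hbar^{l+1}).$$

Induction proves existence. Two choices of $V_l$ differ by a cocycle of ghost number zero, and Theorem 5 describes these.

Now put $\hat Q=B'(V)$. Differentiating (9) at a solution of (10) gives $\hat Q^2=0$. If $\hat Q\hat F=\hbar^la+O(\hbar^{l+1})$, then $Qa=0$. Since $H^1(\mathfrak L_f,Q)=0$, a correction of $\hat F$ at order $\hbar^l$ removes $a$. Induction completes the proof. ∎

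Theorem 7 is local. It holds on all globally hyperbolic backgrounds, on or off shell, with no condition on the Cauchy surfaces.

## 7. Proof of Theorem 1

Take $V$ from Theorem 7, and abbreviate $\mathcal S=\mathcal S(V_\chi)$.

**The charge.** By (10), the density of $B(V_\chi)$ is the divergence of a natural current $j$ on $|t|<2$. Let $\chi'$ be supported in $|t|<2$ and equal to 1 on $|t|\le3/2$. Subtracting the divergence of $\chi'j$, we obtain

$$B(V_\chi)=B_++B_-,\qquad\operatorname{supp}B_\pm\subset\{\pm t\ge3/2\}.$$

By (9), $B'(V_\chi)B_++B'(V_\chi)B_-=0$. The two terms are local functionals of $(\Phi,\gamma)$ with disjoint supports and no constant term. Hence each vanishes separately.

Define

$$q=\mathcal R(B_-),\qquad q_+=\mathcal R(B_+).$$

Both are real by unitarity. The operator $\mathcal K-D$ is a left multiplication, and $D$ is a derivation. So (7) gives, for every $Z$,

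$$D(\mathcal S^{-1}\star Z)=\mathcal S^{-1}\star\mathcal KZ-\tfrac i\hbar(q_++q)\star\mathcal S^{-1}\star Z.\tag{11}$$

**Part (a).** Take $Z=T_{V_\chi}(B_-)$. By (8),

$$\mathcal S^{-1}\star\mathcal KZ=\tfrac i\hbar\,\mathcal R\big((B_++B_-)\otimes B_-\big)=\tfrac i\hbar\,q_+\star q.$$

The last step uses that $B_-$ is odd, together with the factorization (3). Now (11) gives

$$Dq=-\tfrac i\hbar\,q\star q.$$

Hence $\mathfrak D^2=0$. Its components of form degree 0, 1 and 2 are the three stated identities.

Both $\delta^r$ and $k$ preserve the on-shell ideal, as do commutators. So $\mathfrak D$ descends to the on-shell algebra. There $k=0$, and therefore $\mathfrak D_0=\frac i\hbar[q_0,\cdot]$ and $q_0\star q_0=0$.

**Part (b).** Put $N(F)=B(V_\chi+F)-B(V_\chi)$. It is supported in $\operatorname{supp}F$, where $\chi=1$, and it has the stated form.

Take $Z=\mathcal S(V_\chi+F)$, and write $Y=\mathcal S^{-1}\star Z=\mathcal R(e^{iF/\hbar})$. The support of $B_+$ is later than that of $F$, and the support of $B_-$ is earlier. Hence (7) and (3) give

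$$\mathcal S^{-1}\star\mathcal KZ=\tfrac i\hbar\Big(q_+\star Y+Y\star q+\mathcal R\big(N(F)\otimes e^{iF/\hbar}\big)\Big).$$

Substituting into (11) proves (b).

**Part (c).** The functional $\int f(X[\bar g+h])\,\mathrm{vol}_{\bar g+h}$ is a $Q$-closed element of $\mathfrak L_f$. Take its completion from Theorem 7.

Every term of the completion contains a factor $(\partial^\alpha f)(X[\bar g_u])$, and so does every current arising from integration by parts. On $\mathcal O$ all these terms have compact support. Restricting the integral to $\mathcal O$ therefore gives a compactly supported local functional $\hat F$ with $B'(V_\chi)\hat F=0$.

The first order of (b) now gives $\mathfrak D\mathcal R(\hat F)=0$. The zero-form part of this equation says that $\mathcal R_0(\hat F)$ is $\mathfrak D_0$-closed. The one-form part says that $\mathfrak D_1\mathcal R_0(\hat F)$ is $\mathfrak D_0$-exact. ∎

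## 8. Conservation is not enough: Takens' problem

In [HW3, Z1] the form $E$ is not removed by cohomology. Instead, one argues that it vanishes once the stress tensor or current is conserved.

Adding a conserved natural tensor $\Theta$ to the stress tensor changes $E$ by a multiple of $\delta\int\Theta^{\mu\nu}\gamma_{\mu\nu}\,\mathrm{vol}$. Without a bound from power counting, that route would thus require every conserved natural tensor to be locally variational.

Whether this is so is Takens' problem for metrics. The answer is yes for tensors of second order [Ta] and third order [AP]. The general case is described as unsolved in [DP].

**Theorem 8.** In every dimension $n\ge2$ there is a natural, symmetric, identically divergence-free tensor of the metric that is not locally variational.

*Proof.* Let $I_a=\Box^{a-1}R$ for $1\le a\le n$. Using a local orientation, define $w$ and $I_0$ by

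$$dI_1\wedge\dots\wedge dI_n=w\,\mathrm{vol},\qquad dw\wedge dI_2\wedge\dots\wedge dI_n=I_0\,\mathrm{vol}.$$

Then $w$ is a pseudoscalar and $I_0$ is a scalar. Integration by parts defines a natural symmetric tensor $\Theta$, independent of the orientation, by

$$\vartheta=\int w\sum_{a=0}^n(-1)^a\,\delta I_a\;dI_0\wedge\dots\widehat{dI_a}\dots\wedge dI_n=\int\Theta^{\mu\nu}\,\delta g_{\mu\nu}\,\mathrm{vol}.$$

For $\delta g=\mathcal L_\xi g$, the sum equals $\iota_\xi(dI_0\wedge\dots\wedge dI_n)$. This vanishes because an $(n+1)$-form is zero. Hence $\nabla_\mu\Theta^{\mu\nu}=0$.

There are metrics with $w\ne0$. For $g=e^{2\varepsilon\phi}\eta$ we have

$$I_a=-2(n-1)\,\varepsilon\,\Box_\eta^a\phi+O(\varepsilon^2).$$

Take $\phi=\sum_a\phi_a$, where $\phi_a$ is a homogeneous polynomial of degree $2a+1$ with $\Box_\eta^a\phi_a=y^a$. Then the $dI_a$ are independent at the origin for small $\varepsilon\ne0$.

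Near such a point, use $x^a=I_a$ as coordinates. Then $\mathrm{vol}=d^nx/w$ and $I_0=w\,\partial_1w$. Let $\hat\delta$ denote variation at fixed $x$. For variations supported in this chart,

$$\vartheta=\int w\,\hat\delta I_0\;d^nx=-\int w\,\partial_1w\;\hat\delta w\;d^nx .$$

Write $\hat\delta w=C(\delta g)$. The linear differential operator $C$ is nonzero, because compactly supported variations can change the volume $\int d^nx/w$. For two variations $\gamma_1,\gamma_2$,

$$\delta\vartheta(\gamma_1,\gamma_2)=\int(C\gamma_1)\,(2w\,\partial_1+\partial_1w)\,(C\gamma_2)\;d^nx .$$

The principal symbol of $C^\dagger(2w\partial_1+\partial_1w)C$ is a nonzero multiple of $w\,\xi_1\,\sigma_C(\xi)\otimes\sigma_C(\xi)$, where $\sigma_C$ is the principal symbol of $C$. It does not vanish identically. So $\delta\vartheta\ne0$, and $\Theta$ violates the Helmholtz conditions. ∎

This tensor has high scaling dimension, so it does not conflict with the power-counting arguments of [Z1].
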